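\documentclass[12pt]{article}
\usepackage{amssymb,amsfonts,amsthm,amsmath}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\arrmu}{\vec{\mu}}
\newcommand{\low}{\mathrm{low}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\Ch}{\operatorname{CC}}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}

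\begin{document}

\title{Stable pairs on Calabi--Yau threefolds\\ and HOMFLY polynomials of algebraic links}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the stable pair invariants of every Calabi--Yau threefold are computed by colored HOMFLY polynomials of algebraic links. The formula holds separately at each one-cycle, with no condition on its singularities or multiplicities. It is an Euler integral of link invariants over a Milnor fiber in a linear system of plane curves. This extends Maulik's theorem from planar curves to arbitrary curves, and from topological Euler characteristics to virtual counts. The proof shows that a Calabi--Yau threefold is, near any compact curve, a twisted form of local $\PP^2$. We also obtain linear relations that determine the lowest order colored HOMFLY series of all plane curves from those of nodal curves.
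\end{abstract}

\tableofcontents

\section{Introduction}

Maulik \cite{maulik} proved that Euler characteristics of spaces of stable pairs on a thickened plane curve singularity are given by the colored HOMFLY polynomial of its link, as conjectured by Oblomkov--Shende \cite{os} and Diaconescu--Hua--Soibelman \cite{dhs}. The curves on a general Calabi--Yau threefold lie outside the scope of this theorem. They need not be planar, no torus action controls their thickenings, and they must be counted with the Behrend weight. In this paper we show that HOMFLY polynomials compute their contributions nevertheless.

\subsection{Local stable pair invariants}

Let $X$ be a smooth quasi-projective complex threefold with a nowhere vanishing holomorphic $3$-form $\Omega$. A stable pair on $X$ consists of a pure one-dimensional sheaf $\calF$ with compact support and a section whose cokernel is zero-dimensional \cite{pt1}. Let $P_n(X)$ be the moduli space of stable pairs with $\chi(\calF)=n$, and let $\nu$ be its Behrend function \cite{behrend}.

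Given an effective compact one-cycle $\gamma$, let $P_n(X,\gamma)\subset P_n(X)$ be the set of pairs for which $\calF$ has cycle $\gamma$. Following \cite{pt2,mt}, we set
$$\sZ(X,\gamma;q)=\sum_n(-q)^n\int_{P_n(X,\gamma)}\nu\,d\chi .$$
When $X$ is projective, the Euler integral of this series over the Chow variety of cycles in class $\beta$ is the Pandharipande--Thomas series of $X$ in that class, with $q$ replaced by $-q$. By Pardon's theorem \cite{pardon}, it therefore determines the Gromov--Witten invariants of $X$ in all genera.

\subsection{The HOMFLY series of a plane curve}

Let $\cL$ be an algebraic link whose components are labelled by partitions $\arrmu$. Let $\sW(\cL,\arrmu^{\,\mathrm t};v,s)$ be the HOMFLY polynomial colored by the transposed partitions, in the conventions of \cite[Section 3.2]{maulik}. Take the coefficient of the lowest power of $v$, expand it at $s=0$, divide by the leading term, and put $q=s^2$. We denote the result by
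$$\sW^{\low}(\cL,\arrmu;q)=1+O(q).$$
For the unknot it is $H_\mu(q)=\prod_{\Box\in\mu}(1-q^{h(\Box)})^{-1}$, where $h$ is the hook length.

Now let $D=\sum m_iD_i$ be an effective divisor on $\PP^2$, with $D_i$ distinct and integral. Let $D_i^\circ$ be the set of points of $D_i$ at which $D_{\red}$ is smooth. A choice of partitions $\mu_i\vdash m_i$ labels the link $\cL_o$ of each singular point $o$ of $D_{\red}$, every branch of $D_i$ receiving $\mu_i$. Writing $\mu_i^{(j)}$ for the $j$-th part, put
$$d_j=\sum_i\mu_i^{(j)}\deg D_i,\qquad \chi(\arrmu)=\sum_{j\ge1}\Big(\frac{d_j(3-d_j)}2+3(j-1)d_j\Big).$$
We define
\begin{equation}\label{defH}
\sH(D)=\sum_{\arrmu}q^{\chi(\arrmu)}\prod_iH_{\mu_i}(q)^{\chi(D_i^\circ)}\prod_{o}\sW^{\low}(\cL_o,\arrmu;q)\in\QQ(q).
\end{equation}
This finite sum depends only on the degrees, multiplicities and topology of the components of $D$ and on its links. It is a constructible function on the linear system $|\calO_{\PP^2}(d)|$. If $D$ is reduced there is one term, and only ordinary HOMFLY polynomials occur.

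\subsection{Main theorem}

Let $\alpha$ be a constructible function and $F$ a holomorphic function on a complex manifold. The Milnor fiber of $F$ at a point $b$ is
$$M_{F,b}=\{b':\ |b'-b|<\epsilon,\ F(b')=F(b)+\delta\},\qquad 0<\delta\ll\epsilon\ll1,$$
and the vanishing cycle function of $\alpha$ is
$$\Phi_F\alpha(b)=\alpha(b)-\int_{M_{F,b}}\alpha\,d\chi .$$

\begin{thm}\label{main}
Let $\gamma$ be a nonzero effective compact one-cycle on $X$. Embed $X$ in a projective space, let $p:X\dashrightarrow\PP^2$ be a general linear projection, and let $D=p_*\gamma$ have degree $d$. There is a holomorphic function $F$, defined near $D$ in $|\calO_{\PP^2}(d)|$, such that
$$\sZ(X,\gamma;q)=(-1)^d\Big(\sH(D)-\int_{M_{F,D}}\sH\,d\chi\Big).$$
\end{thm}

The function $F$ is the contour integral \eqref{defF}, built from $\Omega$ and $p$. It does not depend on $n$, and the same $F$ serves for all cycles close to $\gamma$. The threefold enters the right-hand side only through $F$. The proof uses $\Omega$ only in an analytic neighborhood of $\gamma$.

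The topological vertex \cite{akmv} computes the invariants of a toric Calabi--Yau threefold from colored Hopf links. Theorem \ref{main} is a substitute for it on an arbitrary Calabi--Yau threefold. All algebraic links take the place of Hopf links, and an integral over a Milnor fiber takes the place of torus localization.

\subsection{Relations among algebraic links}

The same method gives information about the link invariants themselves. We say that $D$ has \emph{nodal support} if $D_{\red}$ has at worst nodes. In that case \eqref{defH} involves only unknots and Hopf links.

\begin{thm}\label{relations}
Let $Z\subset|\calO_{\PP^2}(d)|$ be an irreducible subvariety whose general member does not have nodal support. Let $D\in Z$ be general, and let $\xi$ be a general covector at $D$ conormal to $Z$. Then
$$\sH(D)=\int_{M_{F,D}}\sH\,d\chi$$
for every holomorphic germ $F$ with $dF(D)=\xi$. Moreover, $\sH$ is the only constructible function that satisfies these relations and is given by \eqref{defH} on curves with nodal support.
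\end{thm}

\subsection{Strategy and outline}

The locus where $p$ is not a submersion has codimension two, so for general $p$ it misses $\gamma$. Near $\gamma$, the form $\Omega$ gives the fibers of $p$ a translation structure. We use it to embed a neighborhood of $\gamma$ in a torsor under the canonical bundle of an open subset of $\PP^2$. The class of the torsor defines a $1$-form on the linear system, which turns out to be exact. Its primitive is $F$.

We then show that passing from the trivial torsor to this one adds $F$ to a potential whose critical locus is the space of stable pairs. On local invariants, this has the effect of applying $\Phi_F$. The domain of the potential is not proper over the linear system, so this does not follow from the usual compatibility of vanishing cycles with pushforward. We prove it with characteristic cycles. Finally, on the trivial torsor the Behrend weight reduces to a sign, and Maulik's theorem applies.

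Several of these ideas have precedents. Maulik and Toda \cite{mt} used vanishing cycles of a function on the base of a family of planar curves to treat irreducible cycles on local surfaces, and smooth curves of multiplicity one on any $X$. Kinjo and Masuda \cite{km}, using \cite{bcs}, wrote a local curve as a torsor under the canonical bundle of a surface and deduced a critical chart for its moduli of sheaves. Potentials for smooth curves appear in Clemens \cite{clemens}, and our contour integral generalizes Ferrari's for rational curves \cite{ferrari}. Our description of pairs is a twisted version of Diaconescu's ADHM sheaves \cite{diaconescu}, and the sign argument extends one of Jiang and Thomas \cite{jt}. For integral curves, the special role of nodal curves in Theorem \ref{relations} goes back to Migliorini and Shende \cite{ms}. Pardon \cite{pardon} reduces virtual counts to local curves by a generic perturbation of the complex structure; Theorem \ref{main} instead evaluates the contribution of a given cycle on the given threefold.

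In Section 2, we construct the space of stable pairs on all torsors at once. In Section 3, we compare it with $P_n(X)$. In Section 4, we present it as a relative critical locus. In Section 5, we prove the vanishing cycle identity. In Section 6, we prove the two theorems and work out an example. The appendix contains a topological lemma.

\subsection{Further directions}

All our results concern Euler characteristics. Propositions \ref{comparison} and \ref{critical} are isomorphisms of moduli spaces, so one can hope for a motivic version of Theorem \ref{main}; we do not prove one. Its relation to link homology would need care, since a counterexample to the refined conjecture of Oblomkov--Rasmussen--Shende \cite{ors} has been announced \cite{counter}.

\section{Twisted forms of local $\PP^2$}

In this section, we fix $d\geq1$ and $n$, and construct a space of stable pairs that is proper over the cotangent bundle of the linear system.

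\subsection{Setup}

Let $S=\PP^2\setminus\{(0:0:1)\}$. It is the total space of $\calO(1)$ on $\PP^1$, with base coordinate $z$ and fiber coordinate $x$. Let $K$ be the canonical bundle of $\PP^1$. Then $K_S$ is the pullback of $L=K(-1)\cong\calO(-3)$.

Let $B\subset|\calO_{\PP^2}(d)|$ be the open set of curves contained in $S$. We write $D_b$ for the curve corresponding to $b\in B$. It is given by a monic polynomial of degree $d$ in $x$, with roots $x_1,\dots,x_d$. The power sums $b_i=\frac1i\sum_jx_j^i$ give identifications
$$B=\bigoplus_{i=1}^dH^0(\PP^1,\calO(i)),\qquad B^*=\bigoplus_{i=1}^dH^1(\PP^1,K(-i)).$$
The pushforward of $\calO_{D_b}$ to $\PP^1$ is $\bigoplus_{i=1}^d\calO(1-i)\,x^{i-1}$. Hence
\begin{equation}\label{cotangent}
H^0(D_b,K_S)=0,\qquad H^1(D_b,K_S)=B^*=T_b^*B,
\end{equation}
compatibly with algebraic or analytic base change. So $K_S$-torsors over $D_b$ have no automorphisms and are classified by $T^*_bB$, also in families. Let
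$$A_{b,\xi}\to D_b$$
be the torsor with class $\xi$.

To be explicit, represent $\xi$ by the forms $\xi_i=\sum_{k=0}^i\xi_{ik}z^{-k-1}dz$, so that
$$\langle\xi,b\rangle=\sum_i\Res_0\xi_ib_i ,$$
and put $g_\xi(x)=\sum_i\xi_ix^{i-1}$. Then $A_{b,\xi}$ has an $L$-valued fiber coordinate $y$ away from $z=0$, and the fiber coordinate $y-g_\xi(x)$ near $z=0$.

\begin{lem}\label{lifts}
Let $D'$ be an integral component of $D_b$, with normalization $\widetilde D'$. At most one integral compact curve in $A_{b,\xi}$ lies over $D'$. If there is one, it is birational to $D'$, and $\xi$ maps to zero in $H^1(\widetilde D',K_S)$.
\end{lem}

\begin{proof}
Let $\Gamma$ be the normalization of such a curve. The pullback of the torsor to $\Gamma$ has a section. Taking the trace along $\Gamma\to\widetilde D'$ shows that the torsor has a section over $\widetilde D'$. Since $K_S$ has negative degree, a section over $\Gamma$ or over $\widetilde D'$ is unique. So the curve is the image of the unique section over $\widetilde D'$.
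\end{proof}

\subsection{The universal space of pairs}

The map $A_{b,\xi}\to\PP^1$ is affine. The sheaf of a compactly supported stable pair on $A_{b,\xi}$ therefore pushes forward to a vector bundle $V$, on which $x$ and $y$ act. Let $\calP$ be the moduli space of triples consisting of $b$, $\xi$ and such a pair, subject to the conditions that $V$ has rank $d$, that $\chi(V)=n$, and that the characteristic polynomial of $x$ is the equation of $D_b$.

By the Cayley--Hamilton theorem, $\calP$ equivalently parametrizes tuples $(\xi,V,x,y,\sigma)$, with $V$ of rank $d$ and Euler characteristic $n$, such that
\begin{enumerate}
\item[(i)] $x\in H^0(\End V(1))$ and $\sigma\in H^0(V)$;
\item[(ii)] $y$ is a rational section of $\End V\otimes L$, regular away from $0$, and $y-g_\xi(x)$ is regular at $0$;
\item[(iii)] $[x,y]=0$;
\item[(iv)] $\sigma$ generates $V$ under $x$ and $y$ at the generic point of $\PP^1$.
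\end{enumerate}
The group $\CC^*$ acts on $\calP$ by scaling $\xi$ and $y$ together.

\begin{lem}\label{proper}
The space $\calP$ is a scheme, projective over $T^*B$.
\end{lem}

\begin{proof}
Complete $A_{b,\xi}$ to a $\PP^1$-bundle $\overline A_{b,\xi}$ over $D_b$. These schemes form a projective family over $T^*B$. After embedding the family in a projective space, Le Potier's construction \cite{lepotier}, \cite[Section 1]{pt1} shows that stable pairs on its fibers with a given Hilbert polynomial form a scheme projective over $T^*B$.

The section at infinity has normal bundle $K_S^{-1}$, which is ample on $D_b$. Its degree on an integral curve in $\overline A_{b,\xi}$ is thus nonnegative, and is zero exactly when the curve misses it. So the condition that a pair be supported in $A_{b,\xi}$ is numerical, hence open and closed. For such pairs, $d$ and $n$ fix the Hilbert polynomial. The condition on the characteristic polynomial is closed.
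\end{proof}

For a holomorphic function $F$ on an open set $B^\circ\subset B$, let
$$P_F=\calP\times_{T^*B}\mathrm{graph}(dF),\qquad\pi:P_F\to B^\circ .$$
The map $\pi$ is proper. For $F=0$ we get the space $P_0$ of stable pairs of degree $d$ on $\Tot K_S$.

\section{Projection to the plane}

In this section, we show that $P_n(X)$ is isomorphic near $P_n(X,\gamma)$ to one of the spaces $P_F$. Let $C$ be the reduced support of $\gamma$.

\subsection{Choice of projection}

Embed $X\subset\PP^M$. A general linear projection $p$ to $\PP^2$ has the following properties:
\begin{enumerate}
\item[(a)] $p$ is defined along $C$, and $C\to p(C)$ is finite and birational;
\item[(b)] $p$ is a submersion at every point of $C$.
\end{enumerate}
The first is classical. For the second, the cone over the embedded tangent space of $X$ at a point $c$ has dimension four. The map $p$ is a submersion at $c$ if its three linear forms are independent on this space, and this fails in codimension two in the space of projections. As $C$ is a curve, (b) follows. Only (a) and (b) will be used.

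Choose coordinates so that $p(C)\subset S$, and let $b\in B$ be the point with $D_b=p_*\gamma$.

\subsection{The torsor}

The threefold $\Tot K_S$ has a canonical volume form. Call a local section $y$ of $p^*K_S$ on $X$ a \emph{lift} if $(p,y):X\to\Tot K_S$ pulls this form back to $\Omega$. In coordinates, the condition is $\Omega=dz\wedge dx\wedge dy$. By (b), lifts exist near each point of $C$, by integration along the fibers of $p$. For any lift, $(p,y)$ is a local biholomorphism. Two lifts differ locally by the pullback of a section of $K_S$.

Choose a rational function $h$ on $X$ such that $(z,x,h)$ are local coordinates at the general point of each component of $C$. There is a finite set $\Sigma\subset\PP^1$ over whose complement $C$ is \'etale over $\PP^1$, the map $p$ embeds $C$, and $(z,x,h)$ are local coordinates along $C$.

Away from $\Sigma$, each local branch of $C$ has equations $x=x_C(z)$, $h=h_C(z)$. There is a unique lift vanishing on the surface $h=h_C(z)$. By uniqueness, these lifts glue to a lift $y_+$ near the part of $C$ over $\PP^1\setminus\Sigma$.

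Near the finitely many points of $C$ over $\Sigma$, choose a lift $y_-$. After adding constants, we may assume that $(p,y_-)$ separates these points, so that it embeds a neighborhood of them. Let $\Delta$ be a union of small disjoint open discs around the points of $\Sigma$, such that the part of $C$ over $\overline\Delta$ lies in this neighborhood. Let $\Delta'\subset\Delta$ be a union of smaller closed discs, and let $R=\Delta\setminus\Delta'$.

Over $\overline R$ the map $p$ embeds $C$. Hence, near the part of $C$ over $R$,
$$y_+-y_-=p^*g$$
for a holomorphic section $g$ of $K_S$ on a tube $T$ around $p(C)|_R$. We take each fiber of $T\to R$ to be a union of disjoint discs centered at the points of $p(C)$.

Let $W\subset S$ be a neighborhood of $p(C)$ with $W|_R\subset T$. Glue the trivial $K_S$-torsors over $W|_\Delta$ and $W|_{\PP^1\setminus\Delta'}$ by translation by $g$. This gives a torsor
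$$X'\to W .$$
The maps $(p,y_\pm)$ define a local biholomorphism from a neighborhood of $C$ to $X'$. It is injective on the compact set $C$. So it restricts to an open embedding
\begin{equation}\label{embedding}
U\hookrightarrow X'
\end{equation}
of a smaller neighborhood $U$ of $C$ in $X$.

\subsection{The potential}

Let $B^\circ$ be a neighborhood of $b$ consisting of curves contained in $W$. Let $G$ be the primitive of $g$ in the $x$-direction on $T$ that vanishes on $p(C)$. It takes values in $K$. For $b'\in B^\circ$ with roots $x_j(z)$, define
\begin{equation}\label{defF}
F(b')=\frac1{2\pi i}\oint\sum_{j=1}^dG(z,x_j(z)).
\end{equation}
The contour consists of one positively oriented circle in each annulus of $R$. The integrand is symmetric in the roots, so $F$ is holomorphic.

\begin{lem}\label{exact}
Under \eqref{cotangent}, the class of $X'|_{D_{b'}}$ is $dF(b')$.
\end{lem}

\begin{proof}
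On $D_{b'}|_R$, write $g=\sum_{i=1}^dg_i(z)x^{i-1}$. The class of the torsor sends a tangent vector $\dot b$ to $\frac1{2\pi i}\oint\sum_ig_i\dot b_i$. Wherever the roots are distinct, we have
$$\sum_ig_i\dot b_i=\sum_{i,j}g_ix_j^{i-1}\dot x_j=\sum_jg(z,x_j)\dot x_j ,$$
which is the derivative of the integrand of \eqref{defF}. Both $\sum g_i\dot b_i$ and this derivative are holomorphic in $(z,b')$, so they agree everywhere.
\end{proof}

\begin{prop}\label{comparison}
For every $n$, an analytic neighborhood of $P_n(X,\gamma)$ in $P_n(X)$ is isomorphic, as a complex space, to a neighborhood of $\pi^{-1}(b)$ in $P_F$. The isomorphism identifies $P_n(X,\gamma)$ with $\pi^{-1}(b)$.
\end{prop}

\begin{proof}
By relative GAGA, the complex spaces underlying our moduli spaces represent the corresponding functors of analytic families. Consider an analytic family of compactly supported stable pairs on $X'$, of degree $d$ and Euler characteristic $n$, for which the characteristic polynomial $b'$ of $x$ lies in $B^\circ$. By the Cayley--Hamilton theorem, the family is scheme-theoretically supported on $X'|_{D_{b'}}$. By Lemma \ref{exact} and \eqref{cotangent}, this family of torsors is uniquely isomorphic to $A_{b',dF(b')}$. Conversely, a family in $P_F$ gives such a family on $X'$. So $P_F$ is the moduli space of these pairs.

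By \eqref{embedding}, those among them that are supported in $U$ form an open subspace of both $P_F$ and $P_n(X)$. By Lemma \ref{lifts}, the only integral compact curves in $X'$ over $D_b$ are the components of $C$. By (a), the only cycle on $C$ that pushes forward to $D_b$ is $\gamma$. Hence $\pi^{-1}(b)=P_n(X,\gamma)$.
\end{proof}

By Lemma \ref{lifts}, the same proof applies, with the same $F$, to any cycle supported in $U$ whose pushforward lies in $B^\circ$.

\section{Critical locus description}

We now find one function whose perturbations have all the spaces $P_F$ as critical loci.

\begin{prop}\label{critical}
There is a smooth, locally separated algebraic space $Y$ with a $\CC^*$-action, an invariant map $\pi:Y\to B$, and a function $w$ on $Y$ of weight one, with the following properties.
\begin{enumerate}
\item[(1)] The space $\calP$ is isomorphic, equivariantly and over $T^*B$, to an open subspace of
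$$\{(u,\xi)\in Y\times B^*:\ dw+\pi^*\xi=0\text{ at }u\}.$$
\item[(2)] The function $w$ vanishes on $\calP$.
\item[(3)] $\dim Y\equiv n+d\pmod2$.
\end{enumerate}
In particular, $P_F$ is an open subspace of the critical locus of $w+F\circ\pi$.
\end{prop}

\subsection{Construction}

The idea is to let $x$ and $\sigma$ have poles at $\infty$, and to remove the poles with Lagrange multipliers.

By Lemma \ref{proper}, the bundles $V$ occurring in $\calP$ form a bounded family. Choose $N>0$ such that all of them satisfy
\begin{equation}\label{vanishing}
H^1(V(N\infty))=0,\qquad H^1(\End V(1)(N\infty))=0 .
\end{equation}
Let $\calY$ be the stack of tuples $(V,x,\sigma,\eta,\theta)$, where $V$ is a bundle of rank $d$ and Euler characteristic $n$ satisfying \eqref{vanishing}, and
\begin{align*}
x&\in H^0(\End V(1)(N\infty)),&\eta&\in H^0\big((\End V\otimes L)|_{N\infty}\big),\\
\sigma&\in H^0(V(N\infty)),&\theta&\in H^0\big((V^\vee\otimes K)|_{N\infty}\big).
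\end{align*}
This is a vector bundle over an open part of the stack of bundles. So it is smooth, of dimension
$$-d^2+d^2(N+2)+(n+dN)+d^2N+dN\equiv n+d\pmod2 .$$
Let $\CC^*$ scale $\eta$ and $\theta$, and put
$$w=\Res_\infty\big(\tr(\eta x)+\langle\theta,\sigma\rangle\big).$$
Let the $i$-th component of $\pi$ be the polynomial $\frac1i\tr x^i$ in $z$, truncated to degree at most $i$. Then
$$\langle\xi,\pi\rangle=\sum_i\tfrac1i\Res_0\xi_i\tr x^i .$$

\subsection{Proof of Proposition \ref{critical}}

We compute the critical locus of $w+\langle\xi,\pi\rangle$ relative to $B^*$. By \eqref{vanishing} and Serre duality, each step is valid for families over any $\CC$-algebra, so the computation determines the scheme structure.

The derivatives in $\eta$ and $\theta$ vanish exactly when $x$ and $\sigma$ have no pole at $\infty$. This is condition (i), and it implies $w=0$.

The derivative in $x$ vanishes exactly when
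$$\Res_\infty\tr(\eta\dot x)+\Res_0\tr(g_\xi(x)\dot x)=0\quad\text{for all }\dot x\in H^0(\End V(1)(N\infty)).$$
By Serre duality, this says that there is a section $y$ as in (ii) whose restriction to $N\infty$ is $\eta$. Such a $y$ is unique, because $H^0(\End V\otimes L(-N\infty))=0$ by \eqref{vanishing}. In the same way, the derivative in $\sigma$ vanishes exactly when $\theta$ is the restriction of a section $\tau\in H^0(V^\vee\otimes K)$, again unique.

It remains to deform $V$. Every first order deformation arises by regluing at $z=1$ with a Laurent series $\varphi$ valued in $\End V$. By \eqref{vanishing}, the sections $x$ and $\sigma$ extend to the deformation. Away from $z=1$, the extensions are given by variations $\dot x$ and $\dot\sigma$ such that $\dot x-[\varphi,x]$ and $\dot\sigma-\varphi\sigma$ are regular at $1$. By the residue theorem, the derivative of $w+\langle\xi,\pi\rangle$ is
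$$(\Res_\infty+\Res_0)\big(\tr(y\dot x)+\langle\tau,\dot\sigma\rangle\big)=-\Res_1\tr\big(\varphi\,([x,y]+\sigma\otimes\tau)\big).$$
Since $\varphi$ is arbitrary, the last critical equation is
\begin{equation}\label{adhm}
[x,y]+\sigma\otimes\tau=0 .
\end{equation}

Condition (iv) defines an open part of the critical locus. On it we have $\tau=0$, by the argument of \cite[Proposition 2.8]{nakajima}, which we recall because we need it over a base ring. Trivialize $\calO(1)$ and $K$ locally. We show by induction on length that $\langle\tau,m\sigma\rangle=0$ for every word $m$ in $x$ and $y$. By \eqref{adhm} and the inductive hypothesis, reordering the letters of $m$ does not change this quantity. So we may take $m=x^ay^c$. Then
$$0=\tr\big(x^a[x,y^{c+1}]\big)=-\sum_{k=0}^c\langle\tau,y^{c-k}x^ay^k\sigma\rangle=-(c+1)\langle\tau,m\sigma\rangle .$$
By (iv), $\tau$ now vanishes on an open set meeting every fiber $\PP^1$, so it vanishes. Thus \eqref{adhm} reduces to (iii), and this open part is $\calP$.

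Finally, isomorphisms between two points of $\calY$ are the invertible solutions of a system of inhomogeneous linear equations. It follows that the locus $Y\subset\calY$ of points without automorphisms is open, and that it is an algebraic space whose diagonal is an immersion. An automorphism of a point coming from $\calP$ preserves $y$, by uniqueness, so it is trivial by (iv). Hence $\calP\subset Y\times B^*$. \qed

\section{Vanishing cycle identity}

In this section, we compare the weighted Euler characteristics of the fibers of $P_F$ and $P_0$. We work in the analytic category.

\subsection{Recap of characteristic cycles}

On a complex manifold $M$, the characteristic cycle $\Ch$ is an isomorphism from the group of constructible functions to the group of conic Lagrangian cycles in $T^*M$. We normalize it by $\Ch(1_Z)=(-1)^{\dim Z}[T_Z^*M]$ for a closed submanifold $Z$. We use three known facts.
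\begin{enumerate}
\item[(A)] For a holomorphic function $f$,
$$\Ch(\Phi_f\alpha)=\lim_{t\to0}t^{-1}\big(\Ch(\alpha)+df\big).$$
Here we translate and scale in the fibers of $T^*M$, and the limit is the specialization of cycles. The limit is a normal cone, and the projectivization of this identity is \cite[Theorem 2.10]{massey}. Projectivizing loses nothing: where $f$ is constant the identity is trivial, and elsewhere neither side contains the zero section.

\item[(B)] Let $\pi:M\to B$ be holomorphic, and proper on the support of $\alpha$. Write $\pi_*$ for Euler integration along the fibers. Then $\Ch(\pi_*\alpha)$ is obtained from $\Ch(\alpha)$ by Gysin pullback and proper pushforward in Borel--Moore homology along
$$T^*M\longleftarrow M\times_BT^*B\longrightarrow T^*B .$$
The set on which this class is supported is isotropic. See \cite[Propositions 8.3.11 and 9.4.2]{ks}.

\item[(C)] If a scheme is analytically isomorphic near a point to the critical locus of $f$ on $M$, then its Behrend function there is $(-1)^{\dim M}\Phi_f1_M$. See \cite[Section 1.2]{behrend} and \cite[Section 4]{js}.
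\end{enumerate}

\subsection{The identity}

Let $\nu_F$ be the restriction of $(-1)^{\dim Y}\Phi_{w+F\circ\pi}1_Y$ to $P_F$. By (C), it is the Behrend function of $P_F$.

\begin{prop}\label{identity}
For every holomorphic function $F$ on an open set $B^\circ\subset B$,
$$\pi_*\nu_F=\Phi_F(\pi_*\nu_0).$$
\end{prop}

\begin{proof}
We first argue as if $Y$ were Hausdorff, and justify this at the end.

Let $\mathcal N\subset T^*B$ be the image of $\calP$. It is closed by Lemma \ref{proper}, and conic because of the $\CC^*$-action. On any smooth subvariety of $\calP$, the tautological $1$-form of $T^*B$ pulls back to $\pi^*\xi=-dw$, which is zero because $w$ vanishes there. So $\mathcal N$ is isotropic, and $\dim\mathcal N\le\dim B$.

By Proposition \ref{critical}, $\calP$ is open in the zero locus of the section $e=dw+\pi^*\xi$ of $T^*Y$ over $Y\times B^*$. The localized Euler class of $e$ restricts to a class of dimension $\dim B$ on $\calP$. Its pushforward to $\mathcal N$ is a combination of irreducible components, hence a conic cycle $\Lambda$. We claim that
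\begin{equation}\label{claim}
\Ch(\pi_*\nu_F)=\lim_{t\to0}t^{-1}(\Lambda+dF).
\end{equation}
For $F=0$, the claim gives $\Ch(\pi_*\nu_0)=\Lambda$. The proposition then follows from (A) and the injectivity of $\Ch$.

To prove \eqref{claim}, we work over $B^\circ$. Let $\calG\subset T^*Y\times\CC$ be the closure of the union of the graphs of $t^{-1}d(w+F\circ\pi)$ for $t\neq0$. By (A), its specialization at $t=0$ agrees along $P_F$ with $\Ch(\nu_F)$. Consider the maps
\begin{align*}
j&:Y\times B^*\times\CC\to T^*Y\times\CC,&j(u,\xi,t)&=(u,\pi^*\xi,t),\\
\rho&:Y\times B^*\times\CC\to Y\times B^*,&\rho(u,\xi,t)&=(u,dF(\pi(u))-t\xi).
\end{align*}
On $j^{-1}(\calG)$ we have $d(w+F\circ\pi)=t\,\pi^*\xi$, so $\rho$ maps $j^{-1}(\calG)$ into the zero locus of $e$. The set
$$\calZ=j^{-1}(\calG)\cap\rho^{-1}(\calP)$$
is therefore open in $j^{-1}(\calG)$. It is also closed in $\rho^{-1}(\calP)$, which is a base change of $\calP\to T^*B$. So $\calZ$ is proper over $T^*B^\circ\times\CC$.

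Restrict the Gysin pullback $j^![\calG]$ to $\calZ$, and push it forward to the image of $\calZ$ in $T^*B^\circ\times\CC$. The fiber of this image over $t\ne0$ is $t^{-1}(dF-\mathcal N)$. Its fiber over $t=0$ is isotropic by (B). All fibers thus have dimension at most $\dim B$. So the pushforward is a cycle $\Theta$ of dimension $\dim B+1$ with no component over $t=0$.

Over $t\neq0$, the class $j^![\calG]$ is the localized Euler class of $t^{-1}\rho^*e$. Hence the fiber of $\Theta$ over $t\neq0$ is
$$t^{-1}(dF-\Lambda)=t^{-1}(\Lambda+dF),$$
where the minus sign refers to the fibers of $T^*B$ and we use that $\Lambda$ is conic. The intersection of $\Theta$ with the divisor $t=0$ is then the right-hand side of \eqref{claim}. On the other hand, intersection with this divisor commutes with Gysin pullback and proper pushforward. By (B), it is also the left-hand side.

We now remove the Hausdorff assumption. The claim is local on $B^\circ$, and both sides are conic. So we may restrict to a relatively compact ball in $B^\circ$ and to $|\xi|<1$, $|t|<1$. Then $\rho(\calZ)$ lies in the interior of a compact subset of $\calP$. By Lemma \ref{hausdorff}, this compact set lifts to a Hausdorff manifold $M'$ with a local biholomorphism to $Y\times B^*$. Replace $Y\times B^*\times\CC$ by the pullback of $M'$ along $\rho$. This is a subspace of $M'\times B^*\times\CC$, so it is Hausdorff. Its fiber at $t=0$ is $Y'\times B^*$, where $Y'$ is Hausdorff and locally biholomorphic to $Y$. The argument above applies unchanged to the lift of $\calZ$, with (B) used on a neighborhood of the lift of $P_F$ in $Y'$.
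\end{proof}

\section{Proof of main theorems}

\subsection{Local $\PP^2$}

We first remove the Behrend weight from $P_0$.

\begin{lem}\label{sign}
We have $\pi_*\nu_0=(-1)^{n+d}\,\pi_*1_{P_0}$.
\end{lem}

\begin{proof}
The $\CC^*$-action preserves $\nu_0$ and the fibers of $\pi$. Both sides can therefore be computed on fixed points. Let $u\in P_0$ be fixed, and choose coordinates on $Y$ at $u$ in which $S^1\subset\CC^*$ acts unitarily. Since $w$ has weight one, the $S^1$-action trivializes the Milnor fibration of $w$ at $u$. So the monodromy is the identity, and its Lefschetz number is $\chi(M_{w,u})$. By A'Campo's theorem \cite{acampo}, the Lefschetz number of the monodromy at a critical point is zero. Hence $\nu_0(u)=(-1)^{\dim Y}=(-1)^{n+d}$.
\end{proof}

Next we state the input from \cite{maulik}. Consider a reduced curve germ $\prod f_i=0$ in the plane $\{y=0\}\subset\CC^3$, with link $\cL$, and label its branches by partitions $\mu_i$. The elements $y^{j-1}\prod_if_i^{\mu_i^{(j)}}$, for $j\geq1$, generate the ideal of a Cohen--Macaulay curve. Let $Q_k$ be the space of stable pairs with this scheme-theoretic support whose cokernel has length $k$ and is supported at the origin. The specialization $Q=0$ of \cite[Theorem 1.2]{maulik} says that
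\begin{equation}\label{input}
\sum_{k\ge0}\chi(Q_k)\,q^k=\sW^{\low}(\cL,\arrmu;q).
\end{equation}

\begin{lem}\label{planar}
For every $b\in B$, we have $\sum_nq^n\,\pi_*1_{P_0}(b)=\sH(D_b)$.
\end{lem}

\begin{proof}
We follow \cite[Section 2.5]{maulik}. Write $D_b=\sum m_iD_i$. Pairs whose scheme-theoretic support is not $\CC^*$-invariant contribute nothing to the Euler characteristic. The invariant Cohen--Macaulay curves in $\Tot K_S$ over $D_b$ correspond to choices of partitions $\mu_i\vdash m_i$. Their structure sheaves are
$$\bigoplus_{j\ge1}\calO_{D^{(j)}}\otimes K_S^{1-j},\qquad D^{(j)}=\sum_i\mu_i^{(j)}D_i,$$
with Euler characteristic $\chi(\arrmu)$.

Fix such a curve, and stratify the pairs on it by the support of the cokernel. The generating series factors into punctual series. By \eqref{input}, a singular point $o$ contributes $\sW^{\low}(\cL_o,\arrmu;q)$, and $D_i^\circ$ contributes $H_{\mu_i}(q)^{\chi(D_i^\circ)}$. The sum over $\arrmu$ is \eqref{defH}.
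\end{proof}

Combining Proposition \ref{identity} with the last two lemmas gives, for every holomorphic $F$,
\begin{equation}\label{master}
\sum_n(-q)^n\,\pi_*\nu_F=(-1)^d\,\Phi_F\sH .
\end{equation}

\subsection{Proof of Theorems \ref{main} and \ref{relations}}

For Theorem \ref{main}, take $F$ as in \eqref{defF}. By Proposition \ref{comparison} and (C), the left-hand side of \eqref{master} at $b$ is $\sZ(X,\gamma;q)$. The right-hand side is the required expression. \qed

\medskip
For Theorem \ref{relations}, choose coordinates so that $D=D_b$ lies in $S$. Let the integral components of $D$ have degrees $e_i$ and geometric genera $g_i$, and let $\widetilde D$ be the normalization of $D_{\red}$. The map $\calO_D\to\calO_{\widetilde D}$ has zero-dimensional cokernel, so
\begin{equation}\label{restriction}
T_b^*B=H^1(D,K_S)\to H^1(\widetilde D,K_S)
\end{equation}
is surjective. By Riemann--Roch, its kernel has codimension $r=\sum_i(3e_i+g_i-1)$.

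Zariski's theorem \cite{zariski}, \cite[Section 2]{harris} says that a family of reduced plane curves with these degrees and genera has dimension at most $r$, with equality only if its general member is nodal. Hence $\dim Z<r$. The conormal space of $Z$ at $b$ has codimension $\dim Z$, so a general conormal covector $\xi$ is not in the kernel of \eqref{restriction}. If $dF(b)=\xi$, then Lemma \ref{lifts} shows that the fiber of $P_F$ over $b$ is empty for every $n$. By \eqref{master}, $\Phi_F\sH(b)=0$, which is the stated relation.

For uniqueness, let $\alpha$ be the difference of two functions with the stated properties, and suppose $\alpha\ne0$. Let $Z$ be an irreducible component of the closure of its support. Near a general point $b\in Z$ we have $\alpha=c\cdot1_Z$ with $c\neq0$. In particular, $D_b$ does not have nodal support. Choose $F$ such that $dF(b)$ is a general conormal covector and $F|_Z$ has a nondegenerate critical point at $b$. The Milnor fiber of $F|_Z$ is homotopy equivalent to a sphere of dimension $\dim Z-1$, so
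$$\Phi_F\alpha(b)=(-1)^{\dim Z}c\neq0 .$$
This contradicts the relations. \qed

\subsection{An example}

We check the formula on the double of a $(-1,-1)$-curve. The torsor over $S$ with transition function $g=x\,z^{-2}dz$ is the total space of $\calO(-1)\oplus\calO(-1)$, viewed as an extension of $\calO(1)$ by $\calO(-3)$. Write a conic as $(x-a)^2=c$, with $a\in H^0(\calO(1))$ and $c\in H^0(\calO(2))$. Then $F$ is the coefficient of $z$ in $a^2+c$, and $D$ is the double line $a=c=0$.

By homogeneity, we may replace the Milnor fiber by $\{F=1\}\cong\CC^4$. The double lines in it form a copy of $\CC^*$. The ordered pairs of lines form a smooth affine quadric in $\CC^4$. Both have Euler characteristic zero, so only the smooth conics contribute, and they have Euler characteristic one. On smooth conics, $\sH=q/(1-q)^2$. On the double line, the partitions $(2)$ and $(1,1)$ have $\chi(\arrmu)=1$ and $5$. The formula gives
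$$\frac{q+q^5}{(1-q)^2(1-q^2)^2}-\frac q{(1-q)^2}=\frac{2q^3}{(1-q)^2(1-q^2)^2}.$$
This is the coefficient of $Q^2$ in $\prod_{k\geq1}(1-q^kQ)^k$, the known series of the resolved conifold.

\section{Appendix: Hausdorff neighborhoods}

\begin{lem}\label{hausdorff}
Let $M$ be a complex manifold, not necessarily Hausdorff. Let $E\subset M$ be a locally closed subset that is compact and Hausdorff. Then the inclusion of $E$ factors through a local biholomorphism $M'\to M$ with $M'$ Hausdorff.
\end{lem}

\begin{proof}
Choose finitely many coordinate charts $(U_k,\zeta_k)$, with $E\cap U_k$ closed in $U_k$, and continuous functions $\beta_k$ with compact support in $U_k$, such that the sets $\{\beta_k\neq0\}$ cover $E$. The set $E\cap\operatorname{supp}\beta_k$ is compact, hence closed in $E$. So the germs of $\beta_k$ and $\beta_k\zeta_k$ along $E\cap U_k$ extend by zero to all of $E$. Together they give a section over $E$ of the sheaf of continuous $\RR^m$-valued functions on $M$, for some $m$. The values of this section separate the points of $E$.

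Let $M''$ be the \'etal\'e space of this sheaf. It is a complex manifold, locally biholomorphic to $M$, and our section embeds $E$ in it. The tautological function $M''\to\RR^m$ is continuous and is injective on $E$. So distinct points of $E$ have disjoint neighborhoods in $M''$.

Since $M''$ is locally Hausdorff, its diagonal is locally closed. The set of pairs of distinct points that have no disjoint neighborhoods is therefore closed in $M''\times M''$. It misses $E\times E$. By compactness, it misses $M'\times M'$ for some open neighborhood $M'$ of $E$.
\end{proof}

\end{document}
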